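\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\no{\noindent}
\def\Var{\mathrm{Var}}
\def\Cov{\mathrm{Cov}}
\def\sd{\mathrm{sd}}
\def\T{\top}
\def\ii{\mathrm{i}}
\newcommand{\head}[1]{\par\bigskip\no{\bf #1}\par\nopagebreak\medskip\no\ignorespaces}
\newenvironment{result}[1]{\par\medskip\no{\bf #1.} \em}{\par\medskip}
\def\pf{\no{\em Proof.} }

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\large\bf Replication Variance Estimation Without Asymptotic Linearity}

\bigskip

\hrule

{\small
\begin{quotation}
\no
The jackknife and the bootstrap can give wrong standard errors for statistics that are not asymptotically linear. We determine exactly how small the bias of a general-purpose variance estimator can be. For a statistic of $n$ observations, with $m<n$ further observations available, the minimax relative bias is the value of a polynomial approximation problem, and it tends to zero if and only if $m/\sqrt n\to\infty$. The lower bound holds for all estimators. It is attained by replication weights that depend on neither the statistic nor the data. A stabilized version of the weights yields valid confidence intervals whenever copies of the statistic on overlapping subsamples are jointly asymptotically normal. In particular, one fixed scheme gives consistent standard errors for smooth, strongly convex regression estimators, and for their cross-validation errors, when the dimension is proportional to the sample size. The sub-Gaussian covariate distribution is unknown and the model may be misspecified.
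\end{quotation}
}

\hrule

\head{1. Introduction}
Tukey (1958) suggested that the variance of a statistic be estimated by recomputing it on modified versions of the sample. His jackknife, the bootstrap of Efron (1979) and the delete-$d$ jackknife of Shao and Wu (1989) have become the standard methods of this kind. Their usual justification is that the statistic is close to a sum of independent terms. Efron and Stein (1981) explained what happens otherwise: the jackknife counts the variance due to interactions among $j$ observations $j$ times.

Interactions matter in two much-studied problems. The first is regression with a number of covariates proportional to the sample size. El Karoui and Purdom (2018) showed that the jackknife, the pairs bootstrap and the residual bootstrap all fail there, and that their corrections depend on the covariate distribution. Clart\'e et al.\ (2024) found similar failures for penalized estimators. The estimators can nevertheless be asymptotically normal (Lei, Bickel and El Karoui, 2018), so what is missing is the standard error. The second problem is cross-validation, for which Bengio and Grandvalet (2004) showed that there is no universal unbiased variance estimator. This work leaves two questions which, to our knowledge, have remained open. How small can the bias of a variance estimator be when nothing is assumed about the statistic? Can one resampling scheme be consistent in proportional dimension without knowledge of the covariate distribution?

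Our starting point is the treatment of public-use survey files by Zhao, Rao and Wu (2020). Their analyst does not know the sampling design. Columns of replication weights, prepared without reference to the analysis, replace that knowledge: squared replicate differences supply the variance which calibrates the test. We apply this idea to a different unknown, the interaction structure of the statistic. Our columns come in pairs of varying overlap, and their squared differences are combined with both signs.

This article answers both questions. For a statistic of $n$ observations and $m$ spare observations, we identify the minimax relative bias for every $m<n$. It lies between $\frac13e^{-c_1m^2/n}$ and $3e^{-c_2m^2/n}$, for absolute constants $c_1,c_2>0$. Exact unbiasedness thus requires doubling the sample, whereas vanishing bias requires only slightly more than $\sqrt n$ spare observations. We then bound the estimation error of the replication estimator and prove that it is consistent for high-dimensional regression and cross-validation, with the statistic computed from the full sample.

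Section 2 sets up notation and reviews existing approaches. Section 3 treats bias, Section 4 inference and Section 5 the application. Section 6 discusses limitations, and the Appendix contains the proofs. The polynomial problem that we meet is known from approximate inclusion--exclusion (Linial and Nisan, 1990; Kahn, Linial and Samorodnitsky, 1996). Nadimpalli and Patel (2024) used it in a related way, to estimate the mean of a Boolean function from a small Hamming ball. Our regression analysis uses the leave-one-out expansion of El Karoui (2018) and a normal approximation argument in the spirit of Chatterjee (2008).

\head{2. Variance Components and Existing Approaches}
Let $z_1,\ldots,z_N$ be independent with common distribution $P$, where $N=n+m$ and $1\le m<n$. Let $T$ be a square-integrable function of $n$ observations, not necessarily symmetric. A {\em list} $S$ is an ordered selection of $n$ distinct indices from $\{1,\ldots,N\}$, and $T(S)$ is the statistic computed from those observations. Write $\mu=E\,T(S)$ and $\sigma^2=\Var\,T(S)$.

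The Hoeffding decomposition is $T-\mu=\sum_{A\ne\emptyset}T_A$. Here $T_A$ depends only on the arguments in positions $A\subseteq\{1,\ldots,n\}$ and integrates to zero in each of them (Efron and Stein, 1981). Put $\sigma_j^2=\sum_{|A|=j}\Var\,T_A$, so that $\sigma^2=\sum_{j=1}^n\sigma_j^2$. Suppose $S'$ is obtained from $S$ by replacing the entries in a set $R$ of positions with distinct indices from outside $S$. By orthogonality,
\begin{equation}
\Cov\{T(S),T(S')\}=\sum_{A\neq\emptyset,\;A\cap R=\emptyset}\Var\,T_A\;\ge\;0 . \tag{2.1}
\end{equation}
If $R$ is uniform among sets of size $r\le m$, it follows that
\begin{equation}
\tfrac12E\{T(S)-T(S')\}^2=\sum_{j=1}^n\{1-\pi_r(j)\}\sigma_j^2,\qquad
\pi_r(j)=\binom{n-j}{r}\Big/\binom nr . \tag{2.2}
\end{equation}
On $\{0,\ldots,n\}$, $\pi_r$ is a polynomial of degree exactly $r$, with $\pi_r(0)=1$. Existing approaches fall into three groups.

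\medskip\no
(1) {\em The jackknife and its corrections}: The jackknife uses $r=1$ and has expectation $\sum_jj\sigma_j^2$. Efron and Stein (1981) removed the excess at $j=2$, and the iterated jackknives of Bousquet and Houdr\'e (2019) give alternating bounds of higher order. These are accurate when the high-order components are sufficiently small.

\medskip\no
(2) {\em Smaller samples}: Disjoint subsamples give an unbiased estimator when the statistic uses at most half of the data (Wang and Lindsay, 2014; Xu, Zhu and Shao, 2024). Subsampling (Politis and Romano, 1994) and extrapolation (Wang and Chen, 2015) pass to the full sample through a scaling law for the variance. In proportional dimension that law depends on the loss and on $P$.

\medskip\no
(3) {\em Special structure}: Valid standard errors are available for least squares with many covariates (Cattaneo, Jansson and Newey, 2018; Kline, Saggio and S{\o}lvsten, 2020) and for index models with Gaussian covariates (Sur and Cand\`es, 2019; Bellec, 2025). For cross-validation, Austern and Zhou (2020) and Bayle et al.\ (2020) obtained consistent estimators under stability conditions. Bates, Hastie and Tibshirani (2024) proposed a nested procedure.

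\medskip

None of these approaches controls the relative bias over all statistics when $m$ is small compared with $n$.

\head{3. Replication Weights with Minimax Bias}
{\bf 3.1 \ Paired replication weights}

\medskip\no
Fix real coefficients $c=(c_1,\ldots,c_m)$ and let $\Lambda=\sum_r|c_r|$. Independently of the data, and independently for $b=1,\ldots,B$, carry out the following steps.

\medskip\no
1. Draw $r_b$ with $\Pr(r_b=r)=|c_r|/\Lambda$, and let $\epsilon_b$ be the sign of $c_{r_b}$.

\no
2. Draw a list $S_b$ uniformly at random.

\no
3. Form $S_b'$ by replacing $r_b$ uniformly chosen entries of $S_b$ with indices drawn without replacement from outside $S_b$.

\medskip\no
The replication variance estimator is
\begin{equation}
v=\frac{\Lambda}{2B}\sum_{b=1}^B\epsilon_b\{T(S_b)-T(S_b')\}^2 , \tag{3.1}
\end{equation}
with $v=0$ if $\Lambda=0$. For a symmetric statistic, each replicate is a pair of columns of zero--one weights together with a sign. By (2.2),
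\begin{equation}
Ev=\sum_{j=1}^nM_c(j)\sigma_j^2,\qquad M_c(j)=\sum_{r=1}^mc_r\{1-\pi_r(j)\}. \tag{3.2}
\end{equation}
The relative bias is therefore at most $\delta(c)=\max_{1\le j\le n}|M_c(j)-1|$.

Negative coefficients are essential. If all $c_r\ge0$, then $M_c(1)\le(m/n)M_c(n)$, which forces $\delta(c)\ge(n-m)/(n+m)$.

\head{3.2 \ The minimax relative bias}
Define
\[
\delta_{n,m}=\min\Bigl\{\max_{j=1,\ldots,n}|q(j)|:\ q\mbox{ a real polynomial},\ \deg q\le m,\ q(0)=1\Bigr\}.
\]
This number and a minimizing polynomial can be computed by linear programming.

\begin{result}{Theorem 1}
There are coefficients $c$, depending only on $n$ and $m$, such that $|Ev-\sigma^2|\le\delta_{n,m}\sigma^2$ for every $P$, every square-integrable $T$ and every $B\ge1$.
\end{result}

No estimator has a better guarantee, even one designed for the statistic at hand. Asymptotic normality does not remove the obstruction. To state this, suppose $\sigma>0$, put $Z(S)=\{T(S)-\mu\}/\sigma$, and define
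\begin{equation}
\eta=\sup\bigl|Ee^{\ii W}-e^{-\Var(W)/2}\bigr|,\qquad W=\sum_{l=1}^4t_lZ(S_l). \tag{3.3}
\end{equation}
The supremum is over all fixed lists $S_1,\ldots,S_4$ and all $t\in[-1,1]^4$. Thus $\eta$ measures how far four copies of the statistic are from being jointly normal.

\begin{result}{Theorem 2}
Let $0\le\delta'<\delta_{n,m}$ and $0<\varepsilon<1/2$. There are a finite sample space and a symmetric statistic $T$ such that every function $\tilde v$ of $z_1,\ldots,z_N$ has the following two properties.

\no
(i) For some $P$, $|E\tilde v-\sigma^2|>\delta'\sigma^2$.

\no
(ii) For some $P$ with $\sigma>0$ and $\eta\le\varepsilon$, $\Pr(|\tilde v-\sigma^2|>\delta'\sigma^2)\ge1/2-\varepsilon$.
\end{result}

Hence $\delta_{n,m}$ is the exact minimax relative bias. Its order follows from known results on polynomial approximation.

\begin{result}{Corollary 1}
There are absolute constants $c_1,c_2>0$ such that
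\[
\tfrac13\exp(-c_1m^2/n)\le\delta_{n,m}\le3\exp(-c_2m^2/n),\qquad 1\le m<n .
\]
The variance of every statistic can be estimated with uniformly vanishing relative bias if and only if $m/\sqrt n\to\infty$.
\end{result}

\head{4. Replication Calibrated Inference}
Inference also requires $v$ to concentrate. The next bound holds for all coefficients and involves the statistic only through $\eta$.

\begin{result}{Theorem 3}
If $2\le m<n$ and $\sigma>0$, then
\[
E\,|v-Ev|\le5\Lambda\sigma^2\,(\eta+B^{-1}+N^{-1})^{1/4}.
\]
Consequently $E|v/\sigma^2-1|\le\delta(c)+5\Lambda(\eta+B^{-1}+N^{-1})^{1/4}$.
\end{result}

The coefficients in Theorem 1 may have very large $\Lambda$. With more spare observations, $\Lambda$ can be kept small. Let $C_K$ be the Chebyshev polynomial of degree $K\ge1$, put $\rho=\exp\{-m/(2nK)\}$, and write
\[
q(u)=\frac{C_K(2u/\rho-1)}{C_K(2/\rho-1)}=\sum_{l=0}^Kq_lu^l .
\]
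We use the coefficients
\begin{equation}
c_r=\sum_{l=1}^Kq_l\binom nr(1-\rho^l)^r\rho^{l(n-r)},\qquad r=1,\ldots,m. \tag{4.1}
\end{equation}
Section A.5 shows that
\begin{equation}
\Lambda\le2\cdot6^K,\qquad \delta(c)\le2\exp\{-(2Km/n)^{1/2}\}+2\cdot6^Ke^{-m/6}. \tag{4.2}
\end{equation}

In asymptotic statements $N\to\infty$, and both $P$ and $T$ may change with $N$. We write $T$ for the value on a fixed list.

\begin{result}{Assumption 1}
$0<\sigma^2<\infty$ and $\eta\to0$.
\end{result}

This is a central limit theorem for linear combinations of four copies of $T$. It does not require $\sigma_1^2/\sigma^2\to1$, or any relation between the variances at different sample sizes.

\begin{result}{Corollary 2}
Suppose that Assumption 1 holds and that (4.1) is used.

\no
(i) Let $m/n\to\varepsilon\in(0,1)$ and $B\to\infty$, and fix $K$ with $\delta=2\exp\{-(2K\varepsilon)^{1/2}\}<1$. Then $|v/\sigma^2-1|\le\delta+o_p(1)$. With $\Phi$ the standard normal distribution function, the interval
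\[
T\pm\Phi^{-1}(1-\alpha/2)\{\max(v,0)/(1-\delta)\}^{1/2}
\]
covers $\mu$ with asymptotic probability at least $1-\alpha$.

\no
(ii) Suppose that $\eta=O(N^{-\zeta})$ for some $\zeta>0$, and let
\begin{equation}
m=\lceil N(\log N)^{-1/3}\rceil,\qquad K=\lceil(\log N)^{2/3}\rceil,\qquad B=N. \tag{4.3}
\end{equation}
Then $E|v/\sigma^2-1|\to0$, and $(T-\mu)/|v|^{1/2}$ is asymptotically standard normal.
\end{result}

The scheme in (ii) depends on $N$ alone. It can be released with a data file before any analysis has been chosen.

\head{5. An Application to High-Dimensional Regression and Cross-Validation}
Let $z_i=(x_i,y_i)$ with $x_i\in\mathbb R^p$. For a set $A$ of indices, define
\[
\hat\theta_A=\arg\min_\theta\Bigl\{\sum_{i\in A}\ell(y_i,x_i^\T\theta)+\frac{N\lambda}2|\theta|^2\Bigr\},
\]
where $|\cdot|$ is the Euclidean norm. We consider two statistics,
\begin{equation}
T(S)=a^\T\hat\theta_S\qquad\mbox{and}\qquad
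T(S)=\frac1N\sum_{f=1}^J\sum_{i\in S^{(f)}}\ell\bigl(y_i,x_i^\T\hat\theta_{S\setminus S^{(f)}}\bigr). \tag{5.1}
\end{equation}
Here $a$ is a nonrandom unit vector, $J\ge2$ is fixed, and $S^{(f)}$ consists of the entries of $S$ whose positions equal $f$ modulo $J$. Let $T_N$ be the value of either formula on the full sample $(1,\ldots,N)$. It is the usual estimate of a contrast, or the usual $J$-fold cross-validation error. Primes on $\ell$ denote derivatives in its second argument, and the constants below do not depend on $N$.

\begin{result}{Assumption 2}
$p\le C_0N$, and $E\exp\{(b^\T x)^2/C_0\}\le2$ for every unit vector $b$.
\end{result}

\begin{result}{Assumption 3}
The loss is four times continuously differentiable in its second argument, with $0\le c_0\le\ell''\le C_0$ and $|\ell'''|,|\ell''''|\le C_0$. Each absolute moment of $\ell(y,0)$ and $\ell'(y,0)$ is bounded in $N$.
\end{result}

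\begin{result}{Assumption 4}
$0\le\lambda\le C_0$, and for some $\gamma\in(0,1)$ the quantity
\[
\nu=\lambda+c_0\,\lambda_{\min}\Bigl(N^{-1}\sum_{i\le\gamma N}x_ix_i^\T\Bigr)
\]
satisfies $\limsup_NE\nu^{-q}<\infty$ for every $q>0$. For cross-validation, $\gamma<1-1/J$.
\end{result}

The coordinates of $x$ may be dependent, skewed or discrete, and no model links $y$ to $x$. Assumption 4 is automatic for fixed $\lambda>0$. This covers ridge-penalized logistic, least squares and smooth robust regression, including $p>N$. When $\lambda=0$, it asks for a strongly convex loss and a well-conditioned design.

\begin{result}{Theorem 4}
Let $T$ be either statistic in (5.1). Suppose that Assumptions 2--4 hold and that $\liminf N\,\Var(T_N)>0$. Compute $v$ from (3.1), (4.1) and (4.3). Then $\eta=O(N^{-1/14})$,
\[
E\Bigl|\frac{v}{\Var(T_N)}-1\Bigr|\to0,\qquad\mbox{and}\qquad
\frac{T_N-ET_N}{|v|^{1/2}}\ \stackrel{\cal L}{\longrightarrow}\ {\cal N}(0,1).
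\]
\end{result}

No observations are withheld from the reported statistic. For cross-validation, $ET_N$ is the expected prediction loss at the training sizes used, averaged over the folds. For a contrast, $ET_N$ includes any shrinkage bias. It equals the true contrast in the following case.

\begin{result}{Corollary 3}
Under the conditions of Theorem 4 for $T=a^\T\hat\theta$, suppose that $\lambda=0$ and $y=x^\T\beta+e$, where $e$ is symmetric about zero given $x$. Suppose also that $\ell(y,t)$ is an even function of $y-t$. Then the coverage probability of $T_N\pm\Phi^{-1}(1-\alpha/2)|v|^{1/2}$ for $a^\T\beta$ tends to $1-\alpha$.
\end{result}

Indeed, $\hat\theta-\beta$ is an odd function of the errors, so $ET_N=a^\T\beta$. The error distribution may otherwise vary freely with $x$.

\head{6. Additional Remarks}
For a vector statistic with covariance matrix $\Omega$, replace the squares in (3.1) by outer products. Applying (3.2) to each linear combination shows that $Ev$ lies between $\{1-\delta(c)\}\Omega$ and $\{1+\delta(c)\}\Omega$ in the positive semidefinite order. Now let the dimension be fixed and let $\Omega$ have a positive definite limit. If every nonzero linear combination satisfies Corollary 2(ii), then $v-\Omega\to0$ in probability by polarization. A test statistic $(T-\mu)^\T\Delta(T-\mu)+o_p(1)$, with $\Delta$ fixed, then has a weighted chi-squared limit whose weights are estimated by the eigenvalues of $\Delta v$. This is the calibration of Zhao, Rao and Wu (2020), with linearity of $T$ no longer needed.

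The results have limits. They assume independent and identically distributed units. Theorem 4 does not cover nonsmooth losses, the lasso, or unpenalized Huber and logistic regression, for which Assumption 1 would need separate verification. The estimator $v$ can be negative in a finite sample. The error bounds obtained from (4.3) decrease slowly, and that tuning was chosen to prove consistency. We have not studied numerical performance. In practice one might minimize $\delta(c)$ subject to a bound on $\Lambda$, which is again a linear program and is covered by Theorem 3.

\head{Appendix}
{\bf A.1 \ Lemmas}

\medskip\no
Write $D_b=Z(S_b)-Z(S_b')$. By (2.1), $E(D_b^2\mid S_b,S_b')\le2$. Let $\kappa$ be the covariance of $D_1$ and $D_2$ given the four lists.

\begin{result}{Lemma 1}
If $2\le m<n$, then $E\kappa^2\le4/(N-1)$.
\end{result}

\pf Regard $D_1$ as a random element of $L^2(P^N)$, with the randomness coming from the lists. Let ${\cal E}$ be the finite-dimensional span of its possible values, and define ${\cal K}f=E\{\langle D_1,f\rangle D_1\}$ on ${\cal E}$. This operator is positive semidefinite, with $\mathrm{tr}\,{\cal K}\le2$ and $\mathrm{tr}\,{\cal K}^2=E\kappa^2$. Permuting the $N$ observations preserves the law of $D_1$. Each eigenspace of ${\cal K}$ is therefore a representation of the symmetric group.

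If $f$ is invariant under permutations, then $\langle f,Z(S)\rangle$ does not depend on $S$, so $f\perp{\cal E}$. If $f$ changes sign under transpositions, then transposing two indices outside $S$ gives $\langle f,Z(S)\rangle=0$, and again $f\perp{\cal E}$. Hence ${\cal E}$ contains neither the trivial nor the sign representation. Since $N\ge5$, every other irreducible representation has dimension at least $N-1$. Thus each eigenvalue is at most $2/(N-1)$, and $\mathrm{tr}\,{\cal K}^2\le4/(N-1)$. \hfill$\Box$

\medskip

The next lemma collects two martingale bounds. Let $E_i$ denote expectation given $z_1,\ldots,z_i$, and let $\|\cdot\|_q$ be the $L^q$ norm.

\begin{result}{Lemma 2}
(i) Let $f$ and $f_j$ be functions of independent observations, where $f_j$ does not involve $z_j$. For $q\ge2$,
\[
\|f-Ef\|_q\le C(q)\Bigl(\sum_j\|f-f_j\|_q^2\Bigr)^{1/2}.
\]
(ii) Let $U=\sum_id_i$ be a sum of martingale differences with variance $\tau^2$, and put $\omega=\sum_iEd_i^4+\Var(\sum_iE_{i-1}d_i^2)$. Then
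\[
|Ee^{\ii U}-e^{-\tau^2/2}|\le C\tau^{3/5}\omega^{1/10}.
\]
\end{result}

\pf The $j$th martingale difference of $f$ is $(E_j-E_{j-1})(f-f_j)$. Part (i) follows from the square function inequality (Burkholder, 1973) and Minkowski's inequality.

For (ii), assume $\tau>0$. The theorem of Heyde and Brown (1970) bounds the Kolmogorov distance between $U/\tau$ and the standard normal law by $d=C(\omega/\tau^4)^{1/5}$. By Chebyshev's inequality, their Wasserstein distance is at most $\int\min(d,t^{-2})\,dt=4d^{1/2}$. Finally, $t\mapsto e^{\ii\tau t}$ is $\tau$-Lipschitz. \hfill$\Box$

\head{A.2 \ Proofs of Theorem 1 and Corollary 1}
The polynomials $1-\pi_1,\ldots,1-\pi_m$ form a basis for the polynomials of degree at most $m$ that vanish at zero. Choose $c$ so that $M_c=1-q$, where $q$ attains $\delta_{n,m}$. Theorem 1 follows from (3.2).

For Corollary 1, let $d_n(\varepsilon)$ be the least degree of a polynomial that is within $\varepsilon$ of $0$ at $0$ and within $\varepsilon$ of $1$ at $1,\ldots,n$. This is the approximate degree of the Boolean OR function. For $2^{-n}\le\varepsilon\le1/3$, it lies between two positive absolute multiples of $\{n\log(1/\varepsilon)\}^{1/2}$ (Buhrman et al., 1999; see also de Wolf, 2008).

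The $n$th difference of $q$ vanishes, which gives $\delta_{n,m}\ge1/(2^n-1)$. If $\delta_{n,m}\le1/3$, the inequality $d_n(\delta_{n,m})\le m$ therefore gives the lower bound. Otherwise that bound is trivial.

For the upper bound, take $\varepsilon=\exp(-c_2m^2/n)$ with $c_2$ small. If $\varepsilon>1/3$, use $\delta_{n,m}\le1$. Otherwise there is an $\varepsilon$-approximating polynomial $u$ of degree at most $m$, and $q=(1-u)/\{1-u(0)\}$ shows that $\delta_{n,m}\le3\varepsilon/2$. The last assertion follows from these bounds and Theorems 1 and 2.

\head{A.3 \ Proof of Theorem 2}
Write $\delta=\delta_{n,m}$. The choice $q(j)=1-2j/(n+1)$ shows that $\delta<1$. We construct two priors on $P$ under which the data have the same law, while $\sigma^2$ is close to $(1+\delta)/2$ and $(1-\delta)/2$ respectively.

\medskip\no{\em Step 1: two sets of variance components.}
The number $\delta$ is the distance, in the maximum norm on $\{1,\ldots,n\}$, from the constant $1$ to the polynomials of degree at most $m$ that vanish at zero. By duality there is a vector $(u_1,\ldots,u_n)$ that annihilates those polynomials and satisfies $\sum_j|u_j|=1$ and $\sum_ju_j=\delta$. Put $u_0=-\delta$, and let $u_j^+$ and $u_j^-$ be the positive and negative parts of $u_j$. Then
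\begin{equation}
\sum_{j=0}^nu_j^+\pi_r(j)=\sum_{j=0}^nu_j^-\pi_r(j)\quad(0\le r\le m),\qquad
\sum_{j=1}^nu_j^\pm=\frac{1\pm\delta}2 . \tag{A.1}
\end{equation}

Take $L$ labels, and independent standard normal variables $g_A$ indexed by sets of labels, including the empty set. For each set $I$ of $n$ labels define
\[
t_I^\pm=\sum_{j=0}^n\Bigl\{u_j^\pm\Big/\binom nj\Bigr\}^{1/2}\sum_{A\subseteq I,\,|A|=j}g_A .
\]
If $|I\cap I'|=n-r$, the covariance of $t_I^\pm$ and $t_{I'}^\pm$ is $\sum_ju_j^\pm\pi_r(j)$. Within any collection of at most $N$ labels we have $r\le m$. By (A.1), the two Gaussian arrays restricted to such a collection have the same law.

\medskip\no{\em Step 2: a single statistic.}
Let $\varphi_L$ truncate to $[-L,L]$ and round toward zero to a multiple of $1/L$. Identify its finite range with a cyclic group ${\cal G}$. An observation consists of a label $l$ and one element of ${\cal G}$, called a share, for every $n$-set $I$ containing $l$. If $n$ observations have distinct labels forming the set $I$, let $T$ be the real number identified with the group sum of their shares for $I$. Otherwise let $T=0$. This defines a symmetric statistic on a finite space, by the standard device of additive secret sharing.

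To draw $P$ from the prior $\Pi^\pm$, first generate $t^\pm$. Independently for each $I$, draw its $n$ shares uniformly, subject to their sum being identified with $\varphi_L(t_I^\pm)$. This creates one record for each label. Let $P$ be uniform on the $L$ records. Both priors have finite support.

Condition on the labels in a sample of size $N$. If $I$ is not contained in the observed labels, its observed shares are uniform and independent of the array and of the shares for other sets. The remaining observed shares depend only on the array restricted to the observed labels. By Step 1, the sample has exactly the same marginal law under $\Pi^+$ and $\Pi^-$.

\medskip\no{\em Step 3: the limit $L\to\infty$.}
Keep $n$ and $m$ fixed. Let $Y$ be the finite vector with entries $T(S)-(u_0^\pm)^{1/2}g_\emptyset$, where $S$ ranges over all lists. Let $Y'$ come from a second, conditionally independent sample from the same $P$.

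With probability tending to one, all $2N$ labels are distinct. The rounding error tends to zero, and all moments of $(Y,Y')$ stay bounded. Hence $(Y,Y')$ converges in law, with all moments, to two independent copies of a centered Gaussian vector $Y^\pm$. Each coordinate of $Y^\pm$ has variance $(1\pm\delta)/2$.

For continuous $h$ of polynomial growth, the limits of $Eh(Y)$ and $Eh(Y)h(Y')$ now show that
\[
E\{h(Y)\mid P,g_\emptyset\}\to Eh(Y^\pm)\quad\mbox{in }L^2 .
\]
Linear and quadratic $h$ give convergence of the conditional means and covariances. In particular, $\sigma^2\to(1\pm\delta)/2$ in $L^1(\Pi^\pm)$. Sines and cosines give convergence of the conditional characteristic functions. This is uniform on compact sets, in probability, because second moments bound their Lipschitz constants. Thus $\eta\to0$ in $\Pi^\pm$-probability.

\medskip\no{\em Step 4: conclusion.}
Choose $k$ with
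\[
(1+\delta')(1-\delta)/2<k<(1-\delta')(1+\delta)/2,
\]
and take $L$ large. If (i) failed, the average of $E\tilde v$ would exceed $k$ under $\Pi^+$ and fall below $k$ under $\Pi^-$. This contradicts Step 2.

For (ii), one of the events $\{\tilde v\le k\}$ and $\{\tilde v>k\}$ has common marginal probability at least $1/2$. Suppose it is the first. With $\Pi^+$-probability at least $1-\varepsilon$, we have $(1-\delta')\sigma^2>k$ and $\eta\le\varepsilon$. Some such $P$ must satisfy $\Pr(\tilde v\le k)\ge1/2-\varepsilon$, which proves (ii). For the second event, argue in the same way with $\Pi^-$.

\head{A.4 \ Proof of Theorem 3}
Put $\xi=\eta+B^{-1}+N^{-1}$. Since $E|v|\le\Lambda\sigma^2$, we may assume $\xi\le1$. For $0<s\le1$, write
\[
t^2=2\{1-\cos(st)\}/s^2+h(t),\qquad h\ge0 .
\]
Condition on the lists, and let $d_b\le2$ be the variance of $D_b$. By (3.3),
\[
Eh(D_b)\le d_b-2(1-e^{-s^2d_b/2})/s^2+2\eta/s^2\le s^2+2\eta/s^2 .
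\]
Applying (3.3) to $s(D_1+D_2)$, $s(D_1-D_2)$, $sD_1$ and $sD_2$ gives
\begin{align*}
|\Cov(\cos sD_1,\cos sD_2)|&\le e^{-s^2(d_1+d_2)/2}\{\cosh(s^2\kappa)-1\}+3\eta\\
&\le\kappa^2/2+3\eta .
\end{align*}
Here we used $|\kappa|\le(d_1+d_2)/2$ and $e^{-|t|}(\cosh t-1)\le t^2/2$.

Let $Y_b=\epsilon_b(1-\cos sD_b)$. The conditional means of $Y_1$ and $Y_2$ given the lists are independent. Lemma 1 therefore gives, unconditionally,
\[
\Var\Bigl(B^{-1}\sum_bY_b\Bigr)\le\frac4B+\frac2{N-1}+3\eta\le4\xi .
\]
Combining the two parts of $D_b^2$,
\[
\frac{E|v-Ev|}{\sigma^2}\le\frac\Lambda2\Bigl(\frac{4\xi^{1/2}}{s^2}+2s^2+\frac{4\eta}{s^2}\Bigr).
\]
Taking $s^2=\xi^{1/4}$ proves the first assertion. The second follows from (3.2).

\head{A.5 \ Proofs of (4.2) and Corollary 2}
The roots of $q$ are positive, so its coefficients alternate in sign. Hence
\[
\Lambda\le\sum_l|q_l|=|q(-1)|\le C_K(2/\rho+1)\le(6/\rho)^K\le2\cdot6^K .
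\]
Let $R_l$ be binomial with parameters $n$ and $1-\rho^l$. A uniformly chosen set of size $R_l$ contains each position independently, so $E\pi_{R_l}(j)=\rho^{lj}$. Since $ER_l\le m/2$,
\[
\Pr(R_l>m)\le2^{-m}E2^{R_l}\le2^{-m}e^{m/2}\le e^{-m/6}.
\]
Using $q(1)=1$, we obtain $|M_c(j)-\{1-q(\rho^j)\}|\le2\cdot6^Ke^{-m/6}$.

For $j\ge1$ we have $\rho^j\in[0,\rho]$, and so $|q(\rho^j)|\le1/C_K(2/\rho-1)$. The inequality $\cosh t\le e^{t^2/2}$ gives
\[
C_K(2/\rho-1)=\cosh\{2K\,\mathrm{arccosh}(\rho^{-1/2})\}\ge\tfrac12\exp\{2K(-\log\rho)^{1/2}\}.
\]
This proves (4.2).

Under Assumption 1, $Z(S)$ is tight, and its characteristic function converges to $e^{-t^2/2}$ near zero. Every subsequential limit thus has the standard normal moments and is standard normal. In part (i) of the corollary, $\Lambda$ is bounded and $\delta(c)\le\delta+o(1)$. In part (ii), $\Lambda\le N^{o(1)}$ and $\delta(c)\to0$. Both parts now follow from Theorem 3 and (3.2).

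\head{A.6 \ Lemmas for the regression problem}
We express the statistics as derivatives of optimal values, which are easier to analyze. Let $A$ and $A^*$ be disjoint training and test sets, with at most $N$ observations in all. Write $\ell_k(t)=\ell(y_k,t)$. For $|a|\le1$ and $0\le s\le1$, define
\begin{align*}
Q(\theta)&=Na^\T\theta+\sum_{k\in A^*}\ell_k(x_k^\T\theta),\\
F(\theta)&=\sum_{k\in A}\ell_k(x_k^\T\theta)+\frac{N\lambda}2|\theta|^2+sQ(\theta).
\end{align*}
For the contrast, $NT=Q(\hat\theta_A)$ with $A^*=\emptyset$. For cross-validation, $NT$ is a sum of $J$ such terms with $a=0$. For large $N$, every training set used below has at least $\gamma N$ members, even after a bounded number of deletions.

Let $w_k\in\{1,s\}$ be the weight of observation $k$ in $F$. Let $\theta$ be the minimizer of $F$, and put
\[
V=V(s)=F(\theta),\qquad H=\nabla^2F(\theta)/N,\qquad G=H^{-1},\qquad b_Q=\nabla Q(\theta)/N .
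\]
We write $Y=O_*(a_N)$ if $\limsup_N\|Y\|_q/a_N<\infty$ for every $q$. The bound is uniform over the sets, the indices, $s$, and any nonrandom vectors of norm at most one. These orders multiply by H\"older's inequality and add by Minkowski's inequality. Call a vector $b$ {\em free of $j$} if it is a function of observations other than $z_j$ and $|b|=O_*(1)$. Assumption 2 then gives $x_j^\T b=O_*(1)$.

Let $X$ have rows $x_k^\T$, $k\in A\cup A^*$. A $1/2$-net of the unit sphere gives
\[
E\exp\{\|X\|_{\rm op}^2/(4C_0)\}\le5^p2^N .
\]
Thus $\|X\|_{\rm op}$ and $|x_j|$ are $O_*(N^{1/2})$. By Assumption 4, $F/N$ is strongly convex with a modulus whose inverse is $O_*(1)$. Since $|\nabla F(0)|=O_*(N)$, it follows that $|\theta|$, $\|G\|_{\rm op}$ and $|b_Q|$ are $O_*(1)$.

For $h\ge0$ and $0\le w\le1$, let $\psi$ be the unique solution of $\psi=w\ell'(y,t-h\psi)$, and put
\[
e_w(y,t,h)=w\ell(y,t-h\psi)+h\psi^2/2 .
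\]
Monotonicity of $\ell'$ and implicit differentiation give
\begin{equation}
|\psi|\le|\ell'(y,t)|,\quad \partial_te_w=\psi,\quad \partial_he_w=-\psi^2/2,\quad 0\le\partial_t\psi\le C_0 . \tag{A.2}
\end{equation}

\begin{result}{Lemma 3}
Add an observation $j$, with weight $w$, to $A$ or $A^*$. Mark the resulting quantities by $+$, and put $\Delta=\theta^+-\theta$ and $h=x_j^\T Gx_j/N$.

\no
(i) $|\Delta|=O_*(N^{-1/2})$, and $b^\T\Delta=O_*(N^{-1})$ for every $b$ free of $j$.

\no
(ii) $V^+-V=e_w(y_j,x_j^\T\theta,h)+O_*(N^{-1/2})=O_*(1)$.

\no
(iii) If $b$ is nonrandom with $|b|\le1$, or if $b=b_Q$, then
\[
(b^+)^\T G^+b^+-b^\T Gb=O_*(N^{-1}).
\]
\end{result}

\pf The index $k$ ranges over the original observations. Evaluate $\psi$ at $(y_j,x_j^\T\theta,h)$, so that $\psi=O_*(1)$, and let $\Delta_0=-\psi Gx_j/N$. Then $x_j^\T\Delta_0=-h\psi$. Also $x_k^\T\Delta_0=O_*(N^{-1/2})$, because $Gx_k/N^{1/2}$ is free of $j$.

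In the expansion of $\nabla F^+(\theta+\Delta_0)$, the terms $NH\Delta_0$ and $\psi x_j$ cancel. What remains has norm at most
\[
C\|X\|_{\rm op}\Bigl\{\sum_k(x_k^\T\Delta_0)^4\Bigr\}^{1/2}=O_*(1).
\]
Strong convexity now gives
\[
|\Delta-\Delta_0|=O_*(N^{-1}),\qquad F^+(\theta+\Delta_0)-V^+=O_*(N^{-1}).
\]
This proves (i), and shows that $x_k^\T\Delta=O_*(N^{-1/2})$ and $x_j^\T\theta^+=O_*(1)$. Part (ii) follows because
\[
F^+(\theta+\Delta_0)=V+h\psi^2/2+w\ell_j(x_j^\T\theta-h\psi)+O\Bigl(\sum_k|x_k^\T\Delta_0|^3\Bigr).
\]

For (iii), let $u=Gb$, which is free of $j$. We first claim that
\begin{equation}
|b^+-b|=O_*(N^{-1/2}),\qquad u^\T(b^+-b)=O_*(N^{-1}). \tag{A.3}
\end{equation}
Only $b=b_Q$ needs proof. In that case $b^+-b$ is the sum of three terms:
\begin{itemize}
\item $\ell_j'(x_j^\T\theta^+)x_j/N$, if $j$ joins the test set;
\item $\{N^{-1}\sum_{k\in A^*}\ell_k''(x_k^\T\theta)x_kx_k^\T\}\Delta$;
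\item a remainder of norm at most $CN^{-1}\|X\|_{\rm op}\{\sum_k(x_k^\T\Delta)^4\}^{1/2}=O_*(N^{-1})$.
\end{itemize}
The matrix in braces does not involve $z_j$ and has norm $O_*(1)$. Thus (A.3) follows from (i).

Next, let $\Gamma=H^+-H$. Then
\[
N\Gamma=w\ell_j''(x_j^\T\theta^+)x_jx_j^\T+\sum_kw_k\{\ell_k''(x_k^\T\theta^+)-\ell_k''(x_k^\T\theta)\}x_kx_k^\T .
\]
We have
\begin{align}
\sum_k(x_k^\T\Delta)^2(x_k^\T u)^2&\le\frac{2\psi^2}{N^2}\sum_k(x_j^\T Gx_k)^2(x_k^\T u)^2\notag\\
&\quad+2\|X\|_{\rm op}^2|\Delta-\Delta_0|^2|Xu|^2=O_*(1). \tag{A.4}
\end{align}
Indeed, given the original observations, the sum on the right has $L^q$ norm at most $C(q)\|G\|_{\rm op}^2\|X\|_{\rm op}^2|Xu|^2$. It follows that $|\Gamma u|=O_*(N^{-1/2})$.

Put $\chi=b^+-b-\Gamma u$, so that $|\chi|=O_*(N^{-1/2})$. Since $G^+b^+=u+G^+\chi$, we get $x_j^\T G^+b^+=O_*(1)$. Applying this conclusion to the addition of $k$ to the data without $k$ gives $x_k^\T u=O_*(1)$ for every original $k$. The vector
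\[
\tilde b=N^{-1}\sum_kw_k\ell_k'''(x_k^\T\theta)(x_k^\T u)^2x_k
\]
therefore has norm at most $CN^{-1}\|X\|_{\rm op}\{\sum_k(x_k^\T u)^4\}^{1/2}=O_*(1)$, and it is free of $j$. Taylor expansion, (A.4) and (i) give
\[
u^\T\Gamma u=\tilde b^\T\Delta+O_*(N^{-1})=O_*(N^{-1}).
\]
Finally, $b^+=H^+u+\chi$ yields
\[
(b^+)^\T G^+b^+-b^\T Gb=2u^\T(b^+-b)-u^\T\Gamma u+\chi^\T G^+\chi ,
\]
and each term is $O_*(N^{-1})$. \hfill$\Box$

\begin{result}{Lemma 4}
(i) Uniformly for $0<s\le1$,
\[
\sd\bigl[Q(\hat\theta_A)-\{V(s)-V(0)\}/s\bigr]=O(sN^{1/2}).
\]
(ii) If $A$ and $A^*$ are enlarged by at most $m$ observations in all, the change in $Q(\hat\theta_A)$ has standard deviation $O\{(m/N)^{1/4}N^{1/2}\}$.
\end{result}

\pf Implicit differentiation gives $V'(0)=Q(\hat\theta_A)$ and $V''(s)=-Nb_Q^\T Gb_Q$. By Lemmas 2(i) and 3(iii), $\sd\{V''(s)\}=O(N^{1/2})$ uniformly in $s$. Taylor's formula with integral remainder proves (i).

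For (ii), put $\varepsilon=m/N$, and mark the enlarged problem by $\circ$. The gradient of $F^\circ$ at $\theta$ is $\sum w_k\ell_k'(x_k^\T\theta)x_k$, summed over the new observations. Its norm is $O_*\{(Nm)^{1/2}\}$, so $|\theta^\circ-\theta|=O_*(\varepsilon^{1/2})$.

Now delete an original observation $j$ from both problems. The two values of $x_j^\T\theta$ in Lemma 3(ii) differ by $O_*(\varepsilon^{1/2})$. The two values of $h$ differ by $O_*(\varepsilon)$: condition on $x_j$, and apply Lemma 3(iii) at most $m$ times with $b=x_j/|x_j|$. By (A.2), deleting $j$ changes $V^\circ-V$ by $O_*(\varepsilon^{1/2})$. Deleting a new observation changes it by $O_*(1)$.

Lemma 2(i) therefore gives $\sd(V^\circ-V)=O\{(\varepsilon N)^{1/2}\}$. By (i), the standard deviation in question is $O\{N^{1/2}(s+\varepsilon^{1/2}/s)\}$. Take $s=\varepsilon^{1/4}$. \hfill$\Box$

\head{A.7 \ Proof of Theorem 4}
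{\em Step 1: passage to the full sample.}
Let $T_n=T(1,\ldots,n)$. Its training and test sets are contained in the corresponding sets for $T_N$. Since $m/N\to0$, Lemma 4(ii) gives $\sd(T_N-T_n)=o(N^{-1/2})$. The variance assumption then implies that $\liminf N\sigma^2>0$, and that
\begin{equation}
\frac{\sigma^2}{\Var(T_N)}\to1,\qquad
\Bigl\|\frac{T_N-ET_N}{\sigma}-\frac{T_n-\mu}\sigma\Bigr\|_2\to0 . \tag{A.5}
\end{equation}

\medskip\no{\em Step 2: a martingale approximation.}
Let $W$ be as in (3.3), so that $\Var(W)\le16$. Put $s=N^{-1/14}$ and $k_N=(sN^{1/2})^{-1}$. By Lemma 4(i), $W$ is within $O(s)$ in $L^2$ of
\[
W_0=\sum_l\alpha_l(V_l-EV_l).
\]
This sum has boundedly many terms, each $V_l$ is an optimal value as in Section A.6, and $|\alpha_l|=O(k_N)$. Use a superscript $-i$ for deletion of observation $i$.

Conditioning on $x_i$ and applying Lemmas 2(i) and 3(iii) gives
\[
x_i^\T(G_l^{-i}-EG_l^{-i})x_i/N=O_*(N^{-1/2}).
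\]
If $i$ occurs in problem $l$ with weight $w$, Lemma 3(ii) and (A.2) therefore yield
\[
V_l-V_l^{-i}=g_{li}(z_i,\theta_l^{-i})+O_*(N^{-1/2}),
\]
where
\[
g_{li}(z,\vartheta)=e_w\{y,\;x^\T\vartheta,\;x^\T(EG_l^{-i})x/N\}
\]
is a nonrandom function. Summing over the problems that contain $i$, define
\[
d_i=(E_i-E_{i-1})\sum_l\alpha_lg_{li}(z_i,\theta_l^{-i}),\qquad U=\sum_{i=1}^Nd_i .
\]
The martingale differences of $W_0-U$ have $L^2$ norm $O(k_NN^{-1/2})$. Hence
\begin{equation}
\|W-U\|_2=O(s+k_N)=O(s),\qquad \sum_iEd_i^4=O(k_N^4N). \tag{A.6}
\end{equation}

\medskip\no{\em Step 3: the conditional variance.}
Fix $i$. Let a tilde indicate that $z_{i+1},\ldots,z_N$ have been replaced by independent copies. For $z\sim P$, define
\[
\Psi_{ll'}(\vartheta,\vartheta')=\Cov\{g_{li}(z,\vartheta),g_{l'i}(z,\vartheta')\}.
\]
The fits without $i$ are independent of $z_i$, so
\[
E_{i-1}d_i^2=\sum_{l,l'}\alpha_l\alpha_{l'}E_{i-1}\Psi_{ll'}(\theta_l^{-i},\tilde\theta_{l'}^{-i}).
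\]

By (A.2), the first derivative of $g_{li}$ along a unit vector $b$ is $\psi\,x^\T b$. Its second derivative along unit vectors $b,b'$ is bounded by $C_0|x^\T b|\,|x^\T b'|$. Assumptions 2 and 3 and the Cauchy--Schwarz inequality thus bound the gradient and the Hessian of $\Psi_{ll'}$, in Euclidean and operator norm, by a fixed polynomial in $|\vartheta|+|\vartheta'|$.

Delete one further observation $j$, original or copied, from whichever of the two fits contain it. Expand $\Psi_{ll'}$ about the resulting pair of fits. The gradient there is free of $j$, so the linear term is $O_*(N^{-1})$ by Lemma 3(i). The quadratic remainder has the same order. There are at most $2N$ observations, and Lemma 2(i) gives
\[
\sd\{\Psi_{ll'}(\theta_l^{-i},\tilde\theta_{l'}^{-i})\}=O(N^{-1/2}).
\]
Conditional expectation does not increase variance. Summing standard deviations over $i$, we obtain
\begin{equation}
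\sd\Bigl(\sum_iE_{i-1}d_i^2\Bigr)=O(k_N^2N^{1/2}). \tag{A.7}
\end{equation}

\medskip\no{\em Step 4: conclusion.}
By (A.6) and (A.7), Lemma 2(ii) applies to $U$ with $\tau=O(1)$ and $\omega=O(k_N^4N)=O(N^{-10/14})$. Together with $\|W-U\|_2=O(N^{-1/14})$, this gives
\[
|Ee^{\ii W}-e^{-\Var(W)/2}|=O(N^{-1/14})
\]
uniformly over the lists and coefficients in (3.3). Thus $\eta=O(N^{-1/14})$. The remaining assertions follow from Corollary 2(ii) and (A.5).

\bigskip

\no{\bf References}

\medskip

\begingroup\parindent0pt\everypar{\hangindent1em}

Austern, M. and Zhou, W. (2020). Asymptotics of cross-validation. arXiv:2001.11111.

Bates, S., Hastie, T. and Tibshirani, R. (2024). Cross-validation: what does it estimate and how well does it do it? {\em Journal of the American Statistical Association}, {\bf 119}, 1434--1445.

Bayle, P., Bayle, A., Janson, L. and Mackey, L. (2020). Cross-validation confidence intervals for test error. {\em Advances in Neural Information Processing Systems}, {\bf 33}.

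Bellec, P. C. (2025). Observable adjustments in single-index models for regularized M-estimators with bounded $p/n$. {\em Annals of Statistics}, {\bf 53}.

Bengio, Y. and Grandvalet, Y. (2004). No unbiased estimator of the variance of K-fold cross-validation. {\em Journal of Machine Learning Research}, {\bf 5}, 1089--1105.

Bousquet, O. and Houdr\'e, C. (2019). Iterated jackknives and two-sided variance inequalities. {\em High Dimensional Probability VIII}, 33--40.

Buhrman, H., Cleve, R., de Wolf, R. and Zalka, C. (1999). Bounds for small-error and zero-error quantum algorithms. {\em Proceedings of the 40th Symposium on Foundations of Computer Science}, 358--368.

Burkholder, D. L. (1973). Distribution function inequalities for martingales. {\em Annals of Probability}, {\bf 1}, 19--42.

Cattaneo, M. D., Jansson, M. and Newey, W. K. (2018). Inference in linear regression models with many covariates and heteroscedasticity. {\em Journal of the American Statistical Association}, {\bf 113}, 1350--1361.

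Chatterjee, S. (2008). A new method of normal approximation. {\em Annals of Probability}, {\bf 36}, 1584--1610.

Clart\'e, L., Vandenbroucque, A., Dalle, G., Loureiro, B., Krzakala, F. and Zdeborov\'a, L. (2024). Analysis of bootstrap and subsampling in high-dimensional regularized regression. {\em Proceedings of the 40th Conference on Uncertainty in Artificial Intelligence}.

de Wolf, R. (2008). A note on quantum algorithms and the minimal degree of $\epsilon$-error polynomials for symmetric functions. {\em Quantum Information and Computation}, {\bf 8}, 943--950.

Efron, B. (1979). Bootstrap methods: another look at the jackknife. {\em Annals of Statistics}, {\bf 7}, 1--26.

Efron, B. and Stein, C. (1981). The jackknife estimate of variance. {\em Annals of Statistics}, {\bf 9}, 586--596.

El Karoui, N. (2018). On the impact of predictor geometry on the performance on high-dimensional ridge-regularized generalized robust regression estimators. {\em Probability Theory and Related Fields}, {\bf 170}, 95--175.

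El Karoui, N. and Purdom, E. (2018). Can we trust the bootstrap in high-dimensions? The case of linear models. {\em Journal of Machine Learning Research}, {\bf 19}(5), 1--66.

Heyde, C. C. and Brown, B. M. (1970). On the departure from normality of a certain class of martingales. {\em Annals of Mathematical Statistics}, {\bf 41}, 2161--2165.

Kahn, J., Linial, N. and Samorodnitsky, A. (1996). Inclusion-exclusion: exact and approximate. {\em Combinatorica}, {\bf 16}, 465--477.

Kline, P., Saggio, R. and S{\o}lvsten, M. (2020). Leave-out estimation of variance components. {\em Econometrica}, {\bf 88}, 1859--1898.

Lei, L., Bickel, P. J. and El Karoui, N. (2018). Asymptotics for high dimensional regression M-estimates: fixed design results. {\em Probability Theory and Related Fields}, {\bf 172}, 983--1079.

Linial, N. and Nisan, N. (1990). Approximate inclusion-exclusion. {\em Combinatorica}, {\bf 10}, 349--365.

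Nadimpalli, S. and Patel, S. (2024). Optimal non-adaptive tolerant junta testing via local estimators. {\em Proceedings of the 56th Symposium on Theory of Computing}.

Politis, D. N. and Romano, J. P. (1994). Large sample confidence regions based on subsamples under minimal assumptions. {\em Annals of Statistics}, {\bf 22}, 2031--2050.

Shao, J. and Wu, C. F. J. (1989). A general theory for jackknife variance estimation. {\em Annals of Statistics}, {\bf 17}, 1176--1197.

Sur, P. and Cand\`es, E. J. (2019). A modern maximum-likelihood theory for high-dimensional logistic regression. {\em Proceedings of the National Academy of Sciences}, {\bf 116}, 14516--14525.

Tukey, J. W. (1958). Bias and confidence in not-quite large samples (abstract). {\em Annals of Mathematical Statistics}, {\bf 29}, 614.

Wang, Q. and Chen, S. (2015). A general class of linearly extrapolated variance estimators. {\em Statistics and Probability Letters}, {\bf 98}, 29--38.

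Wang, Q. and Lindsay, B. (2014). Variance estimation of a general U-statistic with application to cross-validation. {\em Statistica Sinica}, {\bf 24}, 1117--1141.

Xu, T., Zhu, R. and Shao, X. (2024). On variance estimation of random forests with infinite-order U-statistics. {\em Electronic Journal of Statistics}, {\bf 18}.

Zhao, P., Rao, J. N. K. and Wu, C. (2020). Empirical likelihood inference with public-use survey data. {\em Electronic Journal of Statistics}, {\bf 14}, 2484--2509.

\endgroup

\end{document}
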